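\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[text={5.8in,8.3in},centering]{geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\renewcommand{\phi}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\lcm}{\operatorname{lcm}}

\begin{document}

\title[Guided construction and sampling of designs]{Guided construction and sampling of designs, orthogonal arrays and $t$-wise uniform permutations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
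Kuperberg, Lovett and Peled proved that orthogonal arrays, $t$-designs and $t$-wise uniform sets of permutations of near-optimal size exist, and asked for an efficient algorithm to find them. We give such an algorithm for all three structures. It covers their whole range of parameters, up to the constant in the exponent, and its expected running time is polynomial in the size of the output. In particular, an exactly $t$-wise uniform set of $n^{O(t)}$ permutations of $n$ points can be found in expected time $n^{O(t)}$. If repetitions are allowed, the construction is deterministic. For every fixed $t$ we also sample these structures almost uniformly in polynomial time, once the number of rows exceeds a polynomial in the length and the alphabet size. We treat a design as a random walk conditioned on its endpoint, and simulate it by backward filtering and forward guiding. The observation noise that this method needs is supplied by an adjustable block of rows, which can be made statistically indistinguishable from independent rows.
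\end{abstract}

\maketitle

\section{Introduction}

Small samples that imitate a large symmetric space are used throughout statistics, coding theory and derandomisation. The standard examples are orthogonal arrays, block designs and $t$-wise uniform families of permutations. Each is a list of words of length $n$ over $q$ letters in which the letters at any $t$ positions have \emph{exactly} the same distribution as in the whole space.

Kuperberg, Lovett and Peled \cite{KLP} proved that all three exist with $\Delta^{O(1)}$ distinct rows, where $\Delta=(eqn/t)^t$. In general this is optimal up to the constant in the exponent. They show that a random walk in a high-dimensional lattice has a positive probability of ending at its mean. That probability is exponentially small in the dimension, so the proof gives no efficient way of finding the objects. They posed an algorithmic version as an open problem.

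We regard this as a problem of conditioning a Markov chain, and apply the Backward Filtering Forward Guiding scheme of van der Meulen, Schauer and Sommer \cite{MSS}. Our method has three parts.
\begin{enumerate}
\item \emph{Backward filtering.} The intractable $h$-function of the walk is replaced by that of a Gaussian walk whose endpoint is observed with noise.
\item \emph{Forward guiding.} The rows are drawn one at a time from the true kernel, tilted by these potentials. If the noise is large enough, the accumulated weight is close to one.
\item \emph{Absorbing.} A block of rows is prepared in advance so that its sum can be shifted by any short lattice vector. The shift plays the role of the noise and makes the final array exact.
\end{enumerate}
This gives polynomial-time constructions for every number of rows $N\ge\Delta^c$ allowed by divisibility, where $c$ is an absolute constant (Theorems \ref{thm:det} and \ref{thm:simple}). All parameters, including $t$, may grow with $n$.

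We then turn from finding one array to drawing a typical one. The absorbing block must now leave no trace in the output. We show that a sampler for strength $t-1$ yields an absorber for strength $t$ whose law is close to that of independent uniform rows. Induction gives a polynomial-time sampler with total variation error $\eps$ whenever $N\ge(\Delta/\eps)^{c_t}$ (Theorem \ref{thm:sample}).

The results have some limits. They concern the three structures treated in \cite{KLP}, and not every instance of the abstract framework of that paper. The algorithms list all rows, and do not compute a single row in time polylogarithmic in $N$. Our exponent $c_t$ for sampling grows at least exponentially in $t$.

\subsection{Related work}

For orthogonal arrays, constructions from linear codes are classical. Harvey and Sahami \cite{HS} gave a deterministic construction of near-optimal size for every alphabet. In this case our constructions add only the freedom to prescribe $N$.

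Teirlinck \cite{Te} constructed simple designs of every strength, with blocks of size $t+1$. The existence theorems of Keevash \cite{Ke} and of Glock, K\"uhn, Lo and Osthus \cite{GKLO} reach the smallest possible sizes, but need $n$ to be large in terms of the block size. We know of no earlier efficient algorithm covering the range of \cite{KLP}.

For permutations with $t\ge4$ and large $n$, the smallest explicit families we know of are those of Finucane, Peled and Yaari \cite{FPY}, with size bound $t^{2n}$. Size $n^{O(t)}$ was known to be attainable efficiently if uniformity is only approximate \cite{KNR}, or if the permutations carry unequal weights \cite{AL}.

Much is known about sampling at strength one, where a design is a binary matrix with given margins. See \cite{JSV,FQW}, and \cite{OA} for integer tables. Binary orthogonal arrays of strength two are normalised partial Hadamard matrices, which were counted asymptotically in \cite{dLL}. We know of no earlier polynomial-time, almost uniform sampler even in that case.

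Several ingredients are borrowed. The guided kernel and the telescoping weight come from \cite{MSS}. Adaptive tilting of conditioned random walks also appears in \cite{BC}. Absorption goes back to \cite{RRS} and is central to \cite{Ke,GKLO}. Signed designs are due to Graver and Jurkat \cite{GJ} and Wilson \cite{Wi}, and the local inversion formula for designs in our appendix is the one used in \cite{KLP}. One step uses the rounding argument of Beck and Fiala \cite{BF}. Hiding short relations in data that look uniform is the idea behind lattice trapdoors \cite{Aj,GPV}, and the second moment computation that we use for it is of the kind found in \cite{MNSZ}.

\subsection{Outline}
Section \ref{sec:prelim} fixes the notation. Sections \ref{sec:filter} and \ref{sec:guide} treat the filter and the guided process, and Section \ref{sec:trial} combines them with an absorber. The constructions are in Section \ref{sec:construct} and the sampler is in Section \ref{sec:sample}. The appendix proves an algebraic lemma.

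\section{Preliminaries: balanced arrays}\label{sec:prelim}

Let $B$ be one of the following sets of words of length $n$ over $q$ letters:
\begin{itemize}
\item[(O)] all words;
\item[(D)] the binary words with exactly $k$ ones, so that $q=2$;
\item[(P)] the permutations of $\{1,\dots,n\}$, so that $q=n$.
\end{itemize}
Unless stated otherwise, $|B|>1$ and $1\le t\le n$. Let $\pi$ be the uniform law on $B$ and let $X\sim\pi$. A \emph{move} changes one letter in case (O), and swaps two unequal letters in cases (D) and (P). Any two words are joined by at most $n$ moves.

A \emph{pattern} assigns letters to at most $t$ positions. The number of patterns, including the empty pattern $\emptyset$, is at most
\[ \Delta=(eqn/t)^t. \]
Note that $\Delta\ge eqn$ and $\Delta\ge(eq)^t$. Constants implicit in $O(\cdot)$ are absolute.

Let $\phi(x)$ be the $0/1$ vector that records which patterns occur in $x$. Put $\mu=\E\phi(X)$ and $\xi(x)=\phi(x)-\mu$. For a tuple or set of words, $\phi$ and $\xi$ denote the sums over its members, which we call rows.

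\begin{definition}
An array $\bx\in B^N$ is \emph{balanced} if $\phi(\bx)=N\mu$. It is \emph{simple} if its rows are distinct.
\end{definition}

In the three cases, a balanced array is an orthogonal array of strength $t$, a $t$-design with blocks of size $k$, and a $t$-wise uniform family of permutations.

Let $\hat L$ be the lattice generated by the vectors $\phi(x)$, and let $L=\{y\in\hat L:y_\emptyset=0\}$. We call $N$ \emph{admissible} if $N\mu\in\hat L$. This is clearly necessary for a balanced array to exist. For designs it amounts to the usual divisibility conditions \cite{GJ,Wi}.

Let $H$ be the real span of $L$ and put $D=\dim H$, so that $1\le D\le\Delta$. The covariance matrix $\Sigma$ of $\phi(X)$ has range $H$. It is rational and can be computed in time $\Delta^{O(1)}$, because its entries involve at most $2t$ positions. We give $H$ the inner product $\ip{y}{y'}=y^\top\Sigma^+y'$, where $\Sigma^+$ is the pseudoinverse, and write $|y|$ for the norm.

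\begin{lemma}\label{lem:geom}
For $y\in H$ and $x\in B$,
\[ \E\ip{y}{\xi(X)}=0,\qquad \E\ip{y}{\xi(X)}^2=|y|^2,\qquad |\xi(x)|^2=D,\qquad \|y\|_\infty\le|y|. \]
\end{lemma}
\begin{proof}
The first two identities follow from the definitions. A group acts transitively on $B$ and permutes the patterns: in case (O) permute the letters at each position, and otherwise permute the positions. It preserves $\mu$ and $\Sigma$. Hence $|\xi(x)|^2$ is constant and equals its mean $\operatorname{tr}(\Sigma^+\Sigma)=D$. Finally, $y_P=\ip{\Sigma e_P}{y}$ for each pattern $P$, and $|\Sigma e_P|^2=\Sigma_{PP}\le1$.
\end{proof}

Short lattice vectors are short integer combinations of a small set of words. The following statement is proved in Appendix \ref{app}.

\begin{lemma}\label{lem:decode}
In time $\Delta^{O(1)}$ one can compute an admissible $N_0\le\Delta^{O(1)}$ and a set $\Gamma\subseteq B$ of size $\Delta^{O(1)}$ with the following property. For $R\ge1$ there is an integer $Z\le\Delta^{O(1)}R$ such that, given $y\in L$ with $|y|\le R$, one can compute in deterministic polynomial time integers $z_\gamma(y)$ with
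\[ y=\sum_{\gamma\in\Gamma}z_\gamma(y)\phi(\gamma),\qquad |z_\gamma(y)|\le Z. \]
\end{lemma}

The empty pattern shows that $\sum_\gamma z_\gamma(y)=0$. We take $z(0)=0$.

\section{Backward filtering}\label{sec:filter}

Fix $N\ge1$, signs $s_1,\dots,s_N\in\{\pm1\}$ and $\delta\in(0,1]$. Let $G$ be an integer with
\begin{equation}\label{eq:G}
G\ge\bigl(C_0D\delta^{-1}\log(N+2)\bigr)^{10},
\end{equation}
where $C_0$ is a large absolute constant. In the algorithms we take $G$ within a factor two of this bound.

Under $\P$, the rows $X_N,\dots,X_1$ are independent with law $\pi$. They drive the chain on $H$ given by
\[ r_N=r,\qquad r_{j-1}=r_j-s_j\xi(X_j). \]
Thus $r_j$ is the displacement still required when $j$ rows remain. The pullback under one step is $\kappa_jf(r)=\E f(r-s_j\xi(X))$. Define
\[ g_j(r)=(G+j)^{-D/2}\exp\left(-\frac{|r|^2}{2(G+j)}\right),\qquad w_j=\frac{\kappa_jg_{j-1}}{g_j}. \]
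We view $g_0$ as the likelihood of an observation of $r_0$ with noise of variance $G$. The exact backward filter is $h_0=g_0$, $h_j=\kappa_jh_{j-1}$. It would equal $g_j$ if the steps were Gaussian.

Call $r$ \emph{regular at time $j$} if $|r|\le(G+j)^{3/5}$. Put $\tau=\exp(-G^{1/5}/8)$. By \eqref{eq:G} and the inequality $\log G\le10G^{1/10}$,
\begin{equation}\label{eq:tau}
(N+1)\tau\le\delta g_N(0)/10.
\end{equation}

\begin{proposition}\label{prop:filter}
There are $\eta_j\ge0$ with $\eta:=\sum_{j=1}^N\eta_j\le\delta/10$ such that the following hold.
\begin{enumerate}
\item If $r$ is regular at time $j\ge1$, then $|\log w_j(r)|\le\eta_j$.
\item For $0\le j\le N$ we have $e^{-\eta}g_j-j\tau\le h_j\le e^{\eta}(g_j+j\tau)$ on $H$.
\item If $r$ is not regular at time $j$, then $h_j(r)\le2(N+1)\tau$.
\end{enumerate}
\end{proposition}
\begin{proof}
Write $b=G+j$, $a=b-1$ and $Y=s_j\ip{r}{\xi(X)}/a$. Since $|\xi(X)|^2=D$,
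\[ \log w_j(r)=\frac D2\Bigl(\log\frac ba-\frac1a\Bigr)-\frac{|r|^2}{2ab}+\log\E e^Y. \]
Let $r$ be regular. By Lemma \ref{lem:geom}, $\E Y=0$, $\E Y^2=|r|^2/a^2$ and
\begin{equation}\label{eq:Y}
|Y|\le|r|\sqrt D/a\le1.
\end{equation}
Taylor expansion gives $\log\E e^Y=|r|^2/(2a^2)+O(\sqrt D|r|^3/a^3)$. Therefore
\[ \log w_j(r)=O(Db^{-2})+\frac{|r|^2}{2a^2b}+O(\sqrt D|r|^3b^{-3})=O(Db^{-6/5}). \]
These bounds sum over $j$ to $O(DG^{-1/5})\le\delta/10$, which proves (1).

If $r$ is not regular, then $g_j(r)\le\tau$. Moreover $|r-s_j\xi(x)|\ge b^{3/5}/2$ for every $x$, so $\kappa_jg_{j-1}(r)\le\tau$. Together with (1), this shows that
\[ e^{-\eta_j}g_j-\tau\le\kappa_jg_{j-1}\le e^{\eta_j}g_j+\tau \]
on all of $H$. Induction on $j$ gives (2), with $\eta_1+\dots+\eta_j$ in place of $\eta$. Statement (3) follows from (2) and $g_j(r)\le\tau$.
\end{proof}

\section{Guiding}\label{sec:guide}

\begin{definition}
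The \emph{guided process} starts from $r_N=r$. For $j=N,\dots,1$ it draws $X_j=x$ with probability
\[ \frac{\pi(x)\,g_{j-1}(r_j-s_j\xi(x))}{\kappa_jg_{j-1}(r_j)}\ \propto\ \exp\left(\frac{s_j\ip{r_j}{\xi(x)}}{G+j-1}\right). \]
It aborts as soon as one of $r_N,\dots,r_0$ is not regular. We write $\P^\circ(\bx)$ for the probability that it draws $\bx\in B^N$ and does not abort.
\end{definition}

By \eqref{eq:Y}, the exponent $Y$ is a rational number in $[-1,1]$. A step can therefore be simulated exactly in expected polynomial time: propose a uniform word and accept it with probability $e^{Y-1}$. Since $\E e^Y\ge1$, no word is drawn with probability above $e/|B|$.

Let $\bar g(y)=g_0(y)\mathbf 1\{|y|\le G^{3/5}\}$.

\begin{theorem}\label{thm:guide}
\begin{enumerate}
\item For every starting point $r\in H$ we have $\E\bar g(r_0)\le2g_N(0)$.
\item If $|r|^2\le\delta N$, then the guided process aborts with probability at most $\delta$, and
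\[ \sum_{\bx\in B^N}\left|\P(\bx)\frac{\bar g(r_0)}{g_N(0)}-\P^\circ(\bx)\right|\le\delta. \]
\end{enumerate}
\end{theorem}
\begin{proof}
Statement (1) follows from Proposition \ref{prop:filter}(2) and \eqref{eq:tau}.

Call a path regular if all its states are regular. Along such a path the potentials telescope:
\begin{equation}\label{eq:weight}
\P(\bx)\,g_0(r_0)=\P^\circ(\bx)\,g_N(r)\prod_{j=1}^Nw_j(r_j).
\end{equation}
The product lies in $[e^{-\eta},e^\eta]$, and $g_N(r)/g_N(0)\in[e^{-\delta/2},1]$. So regular paths contribute at most $3\delta/5$ to the sum in (2).

On the other paths $\P^\circ$ vanishes. Stopping at the first state that is not regular, and using Proposition \ref{prop:filter}(3), gives
\[ \E[g_0(r_0);\ \text{path not regular}]\le2(N+1)\tau\le\delta g_N(0)/5. \]
This proves the inequality.

Finally, sum \eqref{eq:weight} over regular paths. The probability of not aborting is at least
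\[ e^{-\eta}\,\frac{h_N(r)-2(N+1)\tau}{g_N(r)}\ge e^{-2\eta}-\frac{3(N+1)\tau}{g_N(r)}\ge1-\delta.\qedhere \]
\end{proof}

\section{Filtering, guiding and absorbing}\label{sec:trial}

The guided process ends within distance $G^{3/5}$ of its target. The remaining error is removed by the following device.

\begin{definition}
An \emph{absorber} of radius $R$ and length $M$ consists of a random seed $\omega$ and arrays $A(\omega,y)\in B^M$, one for each $y\in L$ with $|y|\le R$, such that
\[ \phi(A(\omega,y))=\phi(A(\omega,0))+y. \]
\end{definition}

The induction in Section \ref{sec:sample} needs signed sums, so we allow them from the start.

\begin{definition}
A \emph{task} consists of signs $s_1,\dots,s_N$, at least half of them positive, and a vector $v\in\hat L$ with $v_\emptyset=\sum_is_i$ and $|v-v_\emptyset\mu|^2\le D$. A \emph{solution} is an array $\bx\in B^N$ with $\sum_is_i\phi(x_i)=v$.
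\end{definition}

For admissible $N$, the balanced arrays are the solutions of the task with all signs positive and $v=N\mu$.

Suppose that we have an absorber of radius $G^{3/5}$ whose length satisfies
\begin{equation}\label{eq:M}
(M+1)^2D\le\delta(N-M).
\end{equation}
Then $M\le N/2$, and we reserve $M$ rows with positive sign for it. One \emph{trial} runs as follows.
\begin{enumerate}
\item Draw $\omega$ and set $r=v-v_\emptyset\mu-\xi(A(\omega,0))$.
\item Run the guided process from $r$ on the other $N-M$ rows.
\item If it does not abort, fill the reserved rows with $A(\omega,r_0)$.
\end{enumerate}

\begin{proposition}\label{prop:trial}
A trial aborts with probability at most $\delta$. Otherwise it returns a solution.
\end{proposition}
\begin{proof}
We have $|r|\le(M+1)\sqrt D$, and \eqref{eq:G} remains true when $N$ decreases. So Theorem \ref{thm:guide}(2) applies for every $\omega$. In the expression for $r_0$ the multiples of $\mu$ cancel, leaving
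\[ r_0=v-\phi(A(\omega,0))-\sum_js_j\phi(X_j)\in L. \]
If the process does not abort, then $|r_0|\le G^{3/5}$. Hence $A(\omega,r_0)$ is defined, and it brings the signed sum to $v$.
\end{proof}

\section{Examples of absorbers and the resulting constructions}\label{sec:construct}

\subsection{Repeated rows}
If only one solution is wanted, the tilt can be replaced by a deterministic choice in the same direction.

\begin{theorem}\label{thm:det}
There is an absolute constant $c$ such that, for every admissible $N\ge\Delta^c$, a balanced array with $N$ rows can be computed in deterministic time $N^{O(1)}$.
\end{theorem}
\begin{proof}
Apply Lemma \ref{lem:decode} with $R=5D^{3/2}$. Let $A(y)$ contain each $\gamma\in\Gamma$ exactly $Z+z_\gamma(y)$ times. This is an absorber of length $M=Z|\Gamma|\le\Delta^{O(1)}$. Start from $r=-\xi(A(0))$, so that $|r|^2\le M^2D$.

Given a state $r\ne0$, put $Y(x)=\ip{r}{\xi(x)}$. Choose a rational $\vartheta\in[|r|\sqrt D,2|r|\sqrt D]$ and let $\lambda=|r|^2/(2\vartheta)$. Then
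\[ \E\bigl[(Y(X)+\vartheta)(Y(X)-\lambda)\bigr]=|r|^2/2>0. \]
The integrand is an explicit combination of at most $\Delta^2$ indicators, each prescribing at most $2t$ letters. Its conditional expectation given a prefix of $X$ can therefore be computed in polynomial time. Fix the letters one at a time, keeping this expectation positive. Since $Y+\vartheta\ge0$, the resulting word $x$ has $Y(x)>\lambda\ge|r|/(4\sqrt D)$. Take it as the next row. If $r=0$, take any word. In either case
\[ |r-\xi(x)|^2\le|r|^2-\frac{|r|}{2\sqrt D}+D. \]
So $|r|^2$ drops by at least $1$ if $|r|\ge4D^{3/2}$, and otherwise its next value is at most $17D^3$. For large $c$ we have $N-M\ge M^2D$, and hence $|r_0|\le R$. As in Proposition \ref{prop:trial}, $r_0\in L$, and $A(r_0)$ completes a balanced array.
\end{proof}

\subsection{Distinct rows}
To avoid repetitions, we replace each copy of $\gamma$ by a signed set of words that lie far from $\gamma$.

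\begin{theorem}\label{thm:simple}
There is an absolute constant $c$ such that, for every admissible $N$ with $\Delta^c\le N\le|B|-\Delta^c$, a randomised algorithm returns a simple balanced array with $N$ rows in expected time $N^{O(1)}$.
\end{theorem}
\begin{proof}
The set $B$ is itself balanced. By taking complements we may assume that $N\le|B|/2$. Let $\delta=1/4$ and $R=G^{3/5}$. Since $\log(N+2)\le\Delta$, Lemma \ref{lem:decode} gives $K:=2Z|\Gamma|\le\Delta^{C_1}$ for an absolute integer $C_1$ that does not depend on $c$. Put $u=8C_1t$.

From $q^n\ge|B|\ge\Delta^c\ge q^{ct}$ we get $n\ge ct$, so we may assume that $n\ge40u$. In case (D) we also have $\min(k,n-k)>10u$, since otherwise $|B|\le(en/10u)^{10u}\le\Delta^{80C_1}$.

\emph{A signed code.} A Hamming ball of radius $u$ in $\mathbb F_2^{10u}$ has at most $2^{4.7u}$ elements. The greedy Gilbert--Varshamov construction therefore gives a linear code $\mathcal C\subseteq\mathbb F_2^{10u}$ with minimum distance at least $u$ and $|\mathcal C|\ge2^{5.3u}$. There are more linear functionals on $\mathcal C$ than vectors of weight at most $t$. Choose a functional $\psi$ that is not the inner product with any such vector. All this takes time $2^{O(u)}\le\Delta^{O(1)}$. By orthogonality of characters,
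\begin{equation}\label{eq:code}
\sum_{a\in\mathcal C}(-1)^{\psi(a)}f(a)=0
\end{equation}
for every function $f$ that depends on at most $t$ coordinates.

\emph{The absorber.} For $\gamma\in\Gamma$, draw a uniformly random sequence of $10u$ moves of $\gamma$ on disjoint positions. For $a\in\mathcal C$, let $\gamma_a$ result from applying the moves selected by $a$. These words are distinct. Each coordinate of $\phi(\gamma_a)$ depends on at most $t$ coordinates of $a$. By \eqref{eq:code}, the sets
\[ T^0=\{\gamma_a:\psi(a)=0,\ a\neq0\},\qquad T^1=\{\gamma_a:\psi(a)=1\} \]
satisfy $\phi(T^1)-\phi(T^0)=\phi(\gamma)$. Draw $2Z$ such pairs for each $\gamma$, all independently.

If $a$ has weight $w\in[u,10u]$, then $\gamma_a$ is uniform on a set of size
\[ \binom nw(q-1)^w,\qquad \binom kw\binom{n-k}w,\qquad \frac{n!}{(n-2w)!\,2^w\,w!} \]
in cases (O), (D) and (P) respectively. Each of these is at least $(qn/8w)^w\ge(qn/80u)^u$. So the probability that two of the $K$ pairs share a word is at most
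\[ \frac12\bigl(K2^{10u}\bigr)^2\Bigl(\frac{80u}{qn}\Bigr)^u\le\frac12\Bigl(\frac{eqn}t\Bigr)^{2C_1t}\Bigl(\frac{2^{30}C_1t}{qn}\Bigr)^{8C_1t}\le\frac12. \]
The last inequality holds for large $c$, because $qn/t\ge c$. Redraw until no word is shared. Let $W$ be the set of all words in the pairs, so that $|W|\le\Delta^{O(1)}$.

Let $A(y)$ take $T^1$ from $Z+z_\gamma(y)$ of the pairs belonging to $\gamma$, and $T^0$ from the others. This is an absorber of radius $R$ and length $M\le|W|$, and its rows are distinct elements of $W$. The length does not depend on $y$ because $y_\emptyset=0$.

\emph{The case $N^3\le|B|$.} For large $c$, condition \eqref{eq:M} holds and we can run a trial. The probability that a guided row lies in $W$ or repeats an earlier row is at most $eN(N+|W|)/|B|\le1/4$. By Proposition \ref{prop:trial}, the trial gives a simple balanced array with probability at least $1/2$. Repeat until it does.

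\emph{The case $N^3>|B|$.} Now we can afford to list $B$. Put $\zeta(x)=(1,\xi(x))\in\mathbb R\oplus H$ and $p=N/|B|\le1/2$. By Lemma \ref{lem:geom}, $|\zeta(x)|^2=D+1$ and $\sum_{x\in B}\zeta(x)\otimes\zeta(x)=|B|\,\mathrm{Id}$. For large $c$, the same sum over $B\setminus W$ has all its eigenvalues at least $|B|/2$. Solve
\[ \sum_{x\in B\setminus W}\ip{\theta}{\zeta(x)}\zeta(x)=p\sum_{x\in W}\zeta(x)-\sum_{x\in A(0)}\zeta(x) \]
for $\theta$. The right-hand side has norm at most $|W|\sqrt{D+1}$, so
\[ |\ip{\theta}{\zeta(x)}|\le2|W|(D+1)/|B|\le p. \]
The numbers $b(x)=p+\ip{\theta}{\zeta(x)}$ therefore satisfy
\[ 0\le b(x)\le1,\qquad \sum_{x\in B\setminus W}b(x)\zeta(x)=(N,0)-\sum_{x\in A(0)}\zeta(x). \]
Compute a vertex of the polytope defined by these constraints. It has at most $D+1$ fractional coordinates, and their sum is an integer. Round them to $0$ or $1$, preserving the sum. This gives a set $T\subseteq B\setminus W$ of size $N-M$ for which $y=N\mu-\phi(A(0))-\phi(T)$ lies in $L$ and has $|y|\le(D+1)\sqrt D\le R$. Return $T\cup A(y)$.
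\end{proof}

\begin{corollary}
For all parameters, a simple balanced array with $\Delta^{O(1)}$ rows can be found in expected time $\Delta^{O(1)}$. This bound is $(2en/t)^{O(t)}$ for $t$-designs and $n^{O(t)}$ for $t$-wise uniform sets of permutations.
\end{corollary}
\begin{proof}
Let $N$ be the least multiple of $N_0$ with $N\ge\Delta^c$. Apply Theorem \ref{thm:simple} if $N\le|B|-\Delta^c$, and return $B$ otherwise.
\end{proof}

\section{Extension to uniform sampling}\label{sec:sample}

The absorbers of Section \ref{sec:construct} contain rows that agree outside $O(t)$ positions. A typical array with polynomially many long random rows has no such pairs. We now remove this bias.

\subsection{Concealed absorbers}

\begin{definition}
An absorber is \emph{$\delta$-concealed} if, for each fixed $y$, the law of $A(\omega,y)$ is within total variation distance $\delta$ of $\pi^{\otimes M}$. A random array is \emph{$\theta$-spread} if, for every $i\ge1$, any $i$ specified rows take any specified values with probability at most $(\theta/|B|)^i$.
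\end{definition}

In a trial the shift $y$ depends on $\omega$. Also, closeness in total variation need not survive conditioning on a rare event. The next proposition deals with both difficulties.

\begin{proposition}\label{prop:transfer}
Consider a task with $N$ rows. Let $\delta\le1/32$ and $\ell=\lceil2\Delta\log_2(3N)\rceil$. Suppose that the trial uses a $\delta$-concealed absorber, that \eqref{eq:M} holds, and that
\begin{equation}\label{eq:big}
G\le N,\qquad 4D\ell M\le N.
\end{equation}
Then solutions exist, and the uniform law on them is $14$-spread. Conditionally on not aborting, the output of the trial is within total variation distance $16\delta$ of this law.
\end{proposition}
\begin{proof}
Put $\mathcal Z=\sum_{y\in L}\bar g(y)$ and $p=g_{N-M}(0)/\mathcal Z$. By Lemma \ref{lem:geom}, the vectors that contribute to $\mathcal Z$ have integer coordinates in $[-N,N]$. Hence $\mathcal Z\le(3N)^\Delta$. Also $g_{N-M}(0)\ge(3N)^{-\Delta}$, so $p\ge2^{-\ell}$.

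Let $Y$ have law $\bar g/\mathcal Z$ on $L$, independently of $\omega$, and let $\beta$ be the law of $A(\omega,Y)$. Concealment gives $\|\beta-\pi^{\otimes M}\|_1\le2\delta$.

\emph{Step 1: the noisy model.} Let $\nu'$ be the restriction of $\beta\otimes\pi^{\otimes(N-M)}$ to the set of solutions, without normalisation. Given $\omega$ and the unreserved rows, the array is a solution exactly when $Y=r_0$. This has probability $\bar g(r_0)/\mathcal Z$. Let $Q$ be the subprobability law of the output of a trial. Applying Theorem \ref{thm:guide}(2) for each $\omega$ gives
\begin{equation}\label{eq:noisy}
\|\nu'/p-Q\|_1\le\delta,\qquad\|Q\|_1\ge1-\delta.
\end{equation}

\emph{Step 2: point probabilities for independent rows.} Let $J$ be a set of rows that omits at most $\ell M$ rows, and let $S_J=\sum_{j\in J}s_j\phi(X_j)$. We claim that
\begin{equation}\label{eq:point}
\sup_{v'}\P(S_J=v')\le7p.
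\end{equation}
By \eqref{eq:big}, $J$ contains $\ell$ disjoint blocks of $M$ rows with positive sign. The number $N'$ of its other rows is at least $N(1-1/(2D))$. The measure $\rho=(\pi^{\otimes M}-\beta)_+$ has mass at most $1/2$, and $\pi^{\otimes M}\le\beta+\rho$. Applying this to one block after another yields
\[ \pi^{\otimes\ell M}\le\sum_{i=1}^\ell\rho^{\otimes(i-1)}\otimes\beta\otimes\pi^{\otimes(\ell-i)M}+\rho^{\otimes\ell}. \]
In the $i$th term, write block $i$ as $A(\omega,Y)$, and fix $\omega$ and the other blocks. The event $S_J=v'$ then reads $Y=r-\sum_js_j\xi(X_j)$ for a fixed vector $r$, where the sum is over the $N'$ other rows. It is impossible unless $r\in H$. By Theorem \ref{thm:guide}(1), its probability is at most $2g_{N'}(0)/\mathcal Z$. Furthermore,
\[ \frac{g_{N'}(0)}{g_{N-M}(0)}\le\Bigl(1-\frac1{2D}\Bigr)^{-D/2}\le\sqrt2. \]
Summing over $i$ gives $\P(S_J=v')\le4\sqrt2\,p+2^{-\ell}\le7p$.

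\emph{Step 3: comparison.} Let $\nu$ be the restriction of $\pi^{\otimes N}$ to the set of solutions. Take $J$ in \eqref{eq:point} to be the unreserved rows. Then
\[ \|\nu-\nu'\|_1\le7p\,\|\pi^{\otimes M}-\beta\|_1\le14\delta p. \]
With \eqref{eq:noisy} this gives $\|\nu/p-Q\|_1\le15\delta$. In particular $\|\nu\|_1\ge(1-16\delta)p\ge p/2$, so solutions exist. The normalisations of $\nu$ and $Q$ are at total variation distance at most $15\delta/(1-\delta)\le16\delta$.

\emph{Step 4: spread.} Prescribe $i$ rows of a uniform solution. If $i\le\ell$, then by \eqref{eq:point} the probability is at most $7p|B|^{-i}/\|\nu\|_1\le14|B|^{-i}$. If $i>\ell$, it is at most $|B|^{-i}/\|\nu\|_1\le2^{\ell+1}|B|^{-i}\le(2/|B|)^i$.
\end{proof}

\subsection{Concealing a move}

A spread array cannot be detected once it is mixed with enough independent rows.

\begin{lemma}\label{lem:hide}
Let $\theta\ge1$ and $\eps\in(0,1]$. Place the rows of a $\theta$-spread array of length $F$ among $M_1\ge\theta F^2/\eps^2$ places by a uniformly random injection. Fill the other places with independent uniform words. The result is within total variation distance $\eps$ of $\pi^{\otimes M_1}$.
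\end{lemma}
\begin{proof}
Let $f_\iota$ be the density of the result with respect to $\pi^{\otimes M_1}$, given the injection $\iota$. Let $f$ be the average of the $f_\iota$. Suppose that the images of $\iota$ and $\iota'$ share $O$ places. Integrating $f_{\iota'}$ over the rows outside the image of $\iota$ leaves a function bounded by $\theta^O$. Hence $\int f_\iota f_{\iota'}\le\theta^O$.

Now take $\iota$ and $\iota'$ independent. A given set of $i$ places lies in the image of $\iota'$ with probability at most $(F/M_1)^i$. Therefore
\[ \int f^2\le\E\theta^O=\sum_i(\theta-1)^i\,\E\binom Oi\le\Bigl(1+\frac{\theta F}{M_1}\Bigr)^F\le e^{\eps^2}. \]
By Cauchy--Schwarz, the distance is at most $\frac12(e^{\eps^2}-1)^{1/2}\le\eps$.
\end{proof}

Consider a move from $(\alpha,x')$ to $(\tilde\alpha,x')$. Here $\alpha$ and $\tilde\alpha$ are the letters on the set $I$ of one or two positions that change, and $x'$ is the rest of the word. The set
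\[ B'=\{w:(\alpha,w)\in B\}=\{w:(\tilde\alpha,w)\in B\} \]
is a family of the same type, and $|B|/|B'|\le\Delta^2$. Let $\phi'$ be its pattern vector of strength $t-1$.

The vector $\phi(\tilde\alpha,w)-\phi(\alpha,w)$ is a linear function of $\phi'(w)$. Indeed, its coordinate at a pattern that avoids $I$ is zero, and a pattern that meets $I$ has at most $t-1$ positions outside $I$. This observation allows induction on $t$.

Let $F=2f+1$, and let $(U_0,\dots,U_f,V_1,\dots,V_f)$ be a solution in $B'$ of the task
\begin{equation}\label{eq:sub}
\sum_{i=0}^f\phi'(U_i)-\sum_{i=1}^f\phi'(V_i)=\phi'(x').
\end{equation}
Let $T^0$ have rows $(\alpha,U_i)$ and $(\tilde\alpha,V_i)$. Let $T^1$ have rows $(\tilde\alpha,U_i)$ and $(\alpha,V_i)$. By linearity,
\begin{equation}\label{eq:switch}
\phi(T^1)-\phi(T^0)=\phi(\tilde\alpha,x')-\phi(\alpha,x').
\end{equation}
Pad both arrays to length $M_1$ as in Lemma \ref{lem:hide}, with the same injection and the same extra words. This preserves \eqref{eq:switch}. We call the padded pair a \emph{switch} for the move, and its two arrays the \emph{states} of the switch.

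\subsection{Induction on the strength}

\begin{theorem}\label{thm:sample}
For every $t$ there is a constant $c_t$ with the following property. Let $\eps\in(0,1/2]$, and consider a task of strength $t$ with $N\ge(\Delta/\eps)^{c_t}$ rows.
\begin{enumerate}
\item Solutions exist, and the uniform law on them is $14$-spread.
\item A randomised algorithm always returns a solution, and its output is within total variation distance $\eps$ of uniform. For fixed $t$, its expected running time is polynomial in $N$.
\end{enumerate}
In particular, this applies to balanced arrays with any admissible number $N\ge(\Delta/\eps)^{c_t}$ of rows.
\end{theorem}
\begin{proof}
We use induction, with $1=c_0\le c_1\le\cdots$. If the strength is zero or the family has only one word, then every array is a solution and both statements hold for all $N$. A strength larger than the word length is equivalent to a strength equal to it. With this convention, passing from $B$ to $B'$ does not increase $\Delta$.

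Let $t\ge1$. Put $\delta=\eps/16$, choose $G$ by \eqref{eq:G}, and apply Lemma \ref{lem:decode} with $R=G^{3/5}$. Fix a word $x_0$, and a path of at most $n$ moves from $x_0$ to each $\gamma\in\Gamma$. List every move of every path $Z$ times in each direction. The list has length at most $K=2nZ|\Gamma|$. For $y\in L$ with $|y|\le R$ we have
\[ y=\sum_{\gamma\in\Gamma}z_\gamma(y)\bigl(\phi(\gamma)-\phi(x_0)\bigr). \]
So $y$ is the sum of the increments of $\phi$ over a sublist that can be computed from $y$ alone.

Set $\eps'=\delta/(2K)$. Let $F$ be the least odd integer with $F\ge(\Delta/\eps')^{c_{t-1}}$, and let $M_1=\lceil14\Delta^2F^2/\eps'^2\rceil$. For each entry of the list build an independent switch, solving \eqref{eq:sub} with the sampler for strength $t-1$ and accuracy $\eps'$. These switches form the seed $\omega$. Let $A(\omega,y)$ use state $T^1$ on the sublist of $y$ and state $T^0$ elsewhere. By \eqref{eq:switch}, this is an absorber of radius $R$ and length $M\le KM_1$.

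If the solution of \eqref{eq:sub} were exactly uniform, it would be $14$-spread in $B'$ by the induction hypothesis. Each unpadded state would then be $14\Delta^2$-spread in $B$. By Lemma \ref{lem:hide}, each padded state would be within $\eps'$ of uniform. The sampler adds an error of at most $\eps'$. For fixed $y$, the choice of states is deterministic and the switches are independent. So the law of $A(\omega,y)$ is within $2K\eps'=\delta$ of uniform, and the absorber is $\delta$-concealed.

The parameters were chosen in the order $G,K,\eps',F,M_1$, and depend on $N$ only through $\log N$. Each of $G$, $M$ and $\ell$ is at most $(\Delta\eps^{-1}\log N)^{O(c_{t-1})}$. Thus \eqref{eq:M} and \eqref{eq:big} hold for all $N\ge(\Delta/\eps)^{c_t}$, provided that $c_t$ is large enough in terms of $c_{t-1}$.

Run independent trials, each with a fresh seed, until one does not abort. Proposition \ref{prop:transfer} gives (1) and the error bound in (2). The expected number of trials is at most two. Each trial makes at most $N$ calls to the sampler for strength $t-1$, each with $F\le N$ rows, and otherwise takes expected time $N^{O(1)}$.
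\end{proof}

\begin{remark}
By (1), a uniform balanced array has a repeated row with probability at most $98N^2/|B|$. So the theorem also gives almost uniform \emph{simple} arrays whenever $N^2=o(|B|)$. For orthogonal arrays and permutations, this includes every $N$ in its range that is bounded by a fixed power of $qn$, as $n\to\infty$.
\end{remark}

\appendix

\section{Proof of Lemma \ref{lem:decode}}\label{app}

We compute, in time $\Delta^{O(1)}$, a set $\Gamma$, a positive integer $m$ and an integer matrix $\Lambda$ with the following two properties. The size of $\Gamma$, the integer $m$ and the entries of $\Lambda$ will all be bounded by $\Delta^{O(1)}$.
\begin{enumerate}
\item[(a)] The vectors $\phi(\gamma)$, $\gamma\in\Gamma$, generate $\hat L$.
\item[(b)] $\sum_\gamma(\Lambda y)_\gamma\phi(\gamma)=my$ for every $y$ in the real span of $\hat L$.
\end{enumerate}
It is enough to find a set for each property and take the union. We write $(n)_j$ for the falling factorial.

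\subsection*{Deduction of the lemma}
By (a), we can compute an integer vector $z^0$ with $\sum z^0_\gamma\phi(\gamma)=y$, since linear Diophantine systems are solvable in polynomial time \cite[Chapter 5]{Sc}. Reduce its entries modulo $m$ to get $z^1$ with entries in $[0,m)$. Then $y'=(y-\sum z^1_\gamma\phi(\gamma))/m$ lies in $\hat L$, and $\|y'\|_\infty\le R+|\Gamma|$ by Lemma \ref{lem:geom}. By (b), $z=z^1+\Lambda y'$ is the required vector.

Put $l_t=\lcm(1,\dots,t)$. We use the standard facts that $l_t\le4^t$ and that $\binom ji$ divides $l_t$ for $i\le j\le t$. The entries of $\mu$ have a common denominator $m'\le\Delta^{O(1)}$. We may take $m'=q^t$ in case (O) and $m'=(n)_t$ in case (P). In case (D), a pattern with $i$ ones on $j$ positions has probability
\[ \binom ki\binom{n-k}{j-i}\Big/\left(\binom nj\binom ji\right), \]
and $\binom nj$ divides $\binom nt\binom tj$. So $m'=\binom nt l_t^2$ works. Applying (b) to $m'\mu$ shows that $N_0=mm'$ is admissible.

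\subsection*{Proof of (a)}
If each coordinate of a function $f$ on a Boolean cube is a polynomial of degree at most $d$, then M\"obius inversion gives
\begin{equation}\label{eq:mobius}
f(1,\dots,1)=\sum_{|S|\le d}\ \sum_{S'\subseteq S}(-1)^{|S\setminus S'|}f(\mathbf 1_{S'}).
\end{equation}
Fix $x_0\in B$. In cases (O) and (D), any word $x$ is reached from $x_0$ by one round of moves on disjoint positions. In case (P) two rounds suffice, because every permutation is a product of two involutions.

Attach a bit to each move, and let $f$ be $\phi$ of the word obtained by performing the selected moves. The letter at one position is determined by adaptively reading at most two bits. So $f$ has degree at most $2t$. By \eqref{eq:mobius}, $\phi(x)$ is an integer combination of pattern vectors of words that differ from $x_0$ in at most $4t$ positions. There are at most $\Delta^4$ such words.

\subsection*{Proof of (b) for orthogonal arrays}
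Here $f$ has degree at most $t$. Write $x_0[P]$ for the word $x_0$ overwritten by the pattern $P$. Then \eqref{eq:mobius} becomes
\[ \phi(x)=\sum_P\phi_P(x)\sum_{P'\subseteq P}(-1)^{|P\setminus P'|}\phi(x_0[P']), \]
where $P$ ranges over the patterns that disagree with $x_0$ at all their positions. Both sides are linear in $\phi(x)$, so (b) holds with $m=1$.

\subsection*{Proof of (b) for designs}
Suppose first that $\min(k,n-k)\le t$. Then $|B|\le\Delta$, and each word $x$ is identified by the pattern $P(x)$ formed by its ones or by its zeros. Hence $y=\sum_xy_{P(x)}\phi(x)$, and we take $m=1$.

Now let $t<k<n-t$, and identify words with $k$-sets. For a $t$-set $a$, let $y_a$ be the coordinate of the all-ones pattern on $a$. These coordinates determine $y$ within the span. Indeed, every pattern indicator is a combination of monomials $x_S=\prod_{i\in S}x_i$ with $|S|\le t$, and $\binom{k-|S|}{t-|S|}x_S=\sum_{a\supseteq S}x_a$ on $B$.

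For each $a$, fix a set $E\supseteq a$ of size $k+t$. Give each of the $\binom{k+t}t\le\Delta$ blocks $b\subseteq E$ the weight
\[ (-1)^j\binom{k-t+j-1}{j}\Big/\binom tj,\qquad j=|a\setminus b|. \]
The blocks containing $a$ have total weight $\binom kt$. Let $a'\subseteq E$ be a $t$-set with $s=|a\setminus a'|\ge1$. Counting blocks by their complements in $E$, we find that those containing $a'$ have total weight
\[ \sum_{j=0}^s(-1)^j\binom sj\binom{k-s}{t-j}\frac{\binom{k-t+j-1}j}{\binom tj}
=\frac{(k-s)!}{t!\,(k-t-1)!}\sum_{j=0}^s(-1)^j\binom sj(k-t+j-1)_{s-1}. \]
This vanishes, being an $s$th difference of a polynomial of degree $s-1$. A $t$-set not contained in $E$ lies in none of these blocks. Multiply the weights by $l_ty_a$ and sum over $a$. This gives (b) with $m=l_t\binom kt$.

\subsection*{Proof of (b) for permutations}
Here $\Delta\ge(en)^t$, so bounds of the form $(2n)^{O(t)}$ suffice. Let $\mathcal Y$ be the set of partitions $\lambda$ of $n$ with $\lambda_1\ge n-t$. It has at most $2^t$ elements. Let $\chi_\lambda$ be the corresponding irreducible characters of $S_n$. We use two standard facts \cite{JK}.
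\begin{itemize}
\item By Young's rule, the constituents of the permutation representation on $j$-tuples of distinct points are exactly those with $\lambda_1\ge n-j$. In particular $\chi_\lambda(1)\le n^t$ for $\lambda\in\mathcal Y$.
\item By the determinantal formula, each $\chi_\lambda$ with $\lambda\in\mathcal Y$ is an explicit signed sum of at most $(t+1)!$ permutation characters. Each of these counts the fixed ordered set partitions $(A_1,A_2,\dots)$ with prescribed part sizes, where $|A_1|\ge\lambda_1$.
\end{itemize}

Put $\mathcal K=\sum_{\lambda\in\mathcal Y}\chi_\lambda(1)\chi_\lambda$. The nonzero coordinates of $\phi$ are matrix entries of the representations in the first fact, with $j\le t$. The formula for isotypic projections therefore gives
\[ \phi(x)=\E\bigl[\mathcal K(X^{-1}x)\,\phi(X)\bigr]. \]
A set partition as in the second fact is fixed by $X^{-1}x$ exactly when $x(A_i)=X(A_i)$ for all $i\ge2$. This condition involves at most $t$ positions of each word. Consequently
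\[ \mathcal K(X^{-1}x)=\sum_{P,P'}\Xi_{P,P'}\,\phi_P(X)\,\phi_{P'}(x) \]
for an explicit integer matrix $\Xi$ with entries bounded by $2^tn^t(t+1)!\,t!$. By linearity, every $y$ in the span satisfies
\begin{equation}\label{eq:reproduce}
y=\sum_P\frac{(\Xi y)_P}{(n)_{|P|}}\,\E\bigl[\phi(X)\mid P\text{ occurs in }X\bigr],
\end{equation}
where $P$ ranges over the patterns with distinct letters.

It remains to express each conditional mean through few words. Fix a word $x_P$ containing $P$, and let $n'=n-|P|$ be the number of free positions. Choose a uniform $j$-set $S$ of free positions and a uniform permutation $\sigma$ of $S$, extended by the identity. Put $v(j)=\E\phi(x_P\circ\sigma)$. This is an average of $(n')_j$ pattern vectors, and the conditional mean in \eqref{eq:reproduce} is $v(n')$.

We claim that $v$ agrees with a polynomial of degree at most $t$ on $t\le j\le n'$. A coordinate of $v$ that is not identically zero is the probability that $\sigma$ extends a given injection $\iota$ from a set $I$ of at most $t$ free positions into the free positions. Let $I_0$ be the set of fixed points of $\iota$, let $I_1=I\setminus I_0$, and let $E=I_1\cup\iota(I_1)$. Then $E$ is disjoint from $I_0$, and $S$ must contain $E$. Summing over $J=S\cap I_0$, the probability is
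\[ \sum_{J\subseteq I_0}\frac{(j)_{|E|+|J|}\,(n'-j)_{|I_0|-|J|}}{(n')_{|E|+|I_0|}}\cdot\frac1{(j)_{|I_1|+|J|}}. \]
Since $|I_1|\le|E|\le2|I_1|$, each term is a polynomial in $j$ of degree at most $|I_1|+|I_0|\le t$. This proves the claim.

If $n'>2t$, Newton's forward difference formula writes $v(n')$ as a combination of $v(t),\dots,v(2t)$ with integer coefficients of size $(2n)^{O(t)}$. If $n'\le2t$, we use $v(n')$ as it stands. Substitute into \eqref{eq:reproduce}. Only $\Delta^{O(1)}$ words appear, and every denominator has the form $(n)_{|P|}(n')_j=(n)_{|P|+j}$ with $j\le2t$. Hence (b) holds with $m=(n)_{\min(n,3t)}$. \qed

\end{document}
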